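\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ricci}{Ricci}
\DeclareMathOperator{\ev}{ev}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Conformal classes, volume, and short closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n\geq 3$.
We prove that every metric $g$ conformal to $g_0$ has a closed geodesic
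of length at most $C\Vol(M,g)^{\frac1n}$, where $C$ depends only on the
conformal class. This answers, within each conformal class, Gromov's
question whether volume controls the length of the shortest closed
geodesic. Nothing is assumed about the curvature of $g$ or the topology of $M$.
For the class of the round sphere it extends Croke's theorem on $S^2$
to all dimensions.

The main estimate holds in every closed Riemannian manifold $M$.
If $q\geq3$ and $f:S^q\to M$ is non-trivial in homology, then $M$ has a
closed geodesic of length at most $C(q)\|df\|_{L^q}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

By a theorem of Lyusternik and Fet \cite{LF}, every closed Riemannian
manifold $M$ has a non-constant periodic geodesic. We call these
\emph{closed geodesics} and write $\ell(M)$ for the length of a shortest one.
In \cite{Gromov} Gromov asked whether
$\ell(M)\leq C(n)\Vol(M)^{\frac1n}$ for all closed $n$-manifolds.
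Croke \cite{Croke} proved this for the two-sphere, which has only one
conformal class up to diffeomorphism. Our first result is that such an
inequality holds in every conformal class in higher dimensions.

\begin{theorem}\label{thm: geodesic}
Let $(M,g_0)$ be a closed Riemannian manifold of dimension $n\geq3$.
There is a constant $C=C(M,g_0)$ such that every metric $g$ conformal
to $g_0$ satisfies
\[ \ell(M,g)\leq C\Vol(M,g)^{\frac1n}. \]
More generally, if $g$ is any Riemannian metric and $\phi$ is a positive
continuous function with $g\leq\phi^2g_0$, then
$\ell(M,g)\leq C\left(\int_M\phi^n\,dV_{g_0}\right)^{\frac1n}$.
\end{theorem}

To our knowledge, no such bound was known for any conformal class on a
simply connected manifold of dimension at least three, including the class of
the round $S^3$. Our constant depends on the conformal class, so we do not
answer Gromov's question with a constant depending only on $n$.

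The theorem comes from an estimate for a width defined by loops.
A $(q-1)$-dimensional cycle of loops in $M$ traces out a $q$-dimensional
homology class $a$. The width $\W(M,a)$ is the infimum, over the cycles that
trace out $a$, of the length of the longest loop; see Section \ref{sec: width}.
If $a\neq0$, then $\ell(M)\leq\W(M,a)$.
Below, $|df|$ is the operator norm and homology has integer coefficients.

\begin{theorem}\label{thm: main}
Let $q\geq3$, let $M$ be a closed Riemannian manifold of any dimension,
and let $f:S^q\to M$ be smooth. Then
\[ \W(M,f_*[S^q])\leq C(q)\left(\int_{S^q}|df|^q\right)^{\frac1q}. \]
If $f_*[S^q]\neq0$, then the right-hand side is also an upper bound for $\ell(M)$.
\end{theorem}

Taking $f$ to be the identity gives the following.

\begin{corollary}
If $n\geq3$ and $g$ is conformal to the round metric on $S^n$, then
\[ \ell(S^n,g)\leq\W\big((S^n,g),[S^n]\big)\leq C(n)\Vol(S^n,g)^{\frac1n}. \]
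\end{corollary}

The constant in Theorem \ref{thm: geodesic} is uniform when the background
metric has controlled geometry.

\begin{corollary}\label{cor: ricci}
If $\Ricci(g_0)\geq-(n-1)$, the injectivity radius of $g_0$ is at least $i>0$,
and $\Vol(M,g_0)\leq V$, then the constant in Theorem \ref{thm: geodesic}
can be chosen to depend only on $n$, $i$ and $V$.
\end{corollary}

In mechanics, a conformal class corresponds to fixing the kinetic energy
and letting the potential vary. We obtain a bound on the action of a periodic
orbit with a constant independent of the potential.

\begin{corollary}\label{cor: mechanics}
Let $(M,g_0)$ be as in Theorem \ref{thm: geodesic}. For $U\in C^\infty(M)$
consider the Hamiltonian $H(x,p)=\frac12|p|_{g_0}^2+U(x)$ on $T^*M$.
Every level $\{H=e\}$ with $e>\max U$ carries a periodic orbit with
\[ \oint p\,dx\leq C(M,g_0)\Vol(\{H\leq e\})^{\frac1n}, \]
where $\Vol$ is the Liouville volume.
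\end{corollary}

\subsection{Previous work}

Gromov \cite{Gromov} proved his inequality for essential manifolds.
On a manifold that is not simply connected, Theorem \ref{thm: geodesic} is a
classical application of the length-area method to non-contractible loops.
The simply connected case is different, because a whole family of loops
must be made short at once.

Croke's constant for $S^2$ was improved by several authors; see
\cite{Sabourau1,Rotman1}. In higher dimensions volume bounds are known
for convex hypersurfaces \cite{Treibergs,Croke} and for metrics near a Zoll
metric \cite{AB}. Other bounds for $\ell(M)$ assume curvature conditions
\cite{NR03,Rotman2,LMR}. Without such conditions, volume is known to bound the
length of a stationary $1$-cycle \cite{NR04} and of a geodesic loop
\cite{Sabourau2}. These need not be closed geodesics.

There are also negative results. Alshawa and Cheng \cite{AlC} constructed
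three-spheres of small volume and diameter that cannot be swept out by
short closed curves. For general Reeb flows, volume does not bound the
least period \cite{Saglam}.

Our method comes from the work of Glynn-Adey and Liokumovich \cite{GAL}.
Building on Korevaar's eigenvalue estimates \cite{Korevaar}, they bounded the
width by hypersurfaces in terms of volume in a conformal class. They cut the
manifold repeatedly along hypersurfaces chosen by the length-area method.
Conformal invariance gives the same estimate at every scale. They stop when
the pieces are almost Euclidean, and then assemble sweep-outs of the pieces.

We follow this scheme, with two additions. The first is that on a well-chosen
hypersurface nearby points can be joined by short paths that depend
\emph{continuously} on their endpoints. The second concerns the assembly.
In \cite{GAL} one adds cycles in $M$, and a sum of loops is not a loop.
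We add cycles in the loop space instead, which is possible in
dimension at least three.

Some further ideas are borrowed. Restricting a map of finite energy to a
generic skeleton is standard in the theory of Sobolev maps \cite{White}.
Passing from one short path to another along a moving connecting path
is in the spirit of Nabutovsky and Rotman \cite{NR13}. The observation that a
family with few parameters need only be in transition at few places
underlies Guth's constructions \cite{Guth07,Guth09}.

\subsection{Plan of the Paper}

In Section \ref{sec: width} we define the width and reduce
Theorem \ref{thm: main} to a statement about one cycle of loops,
lying on the boundary of a cube.

In Section \ref{sec: grid} we choose a dyadic grid whose walls carry
little energy at all scales.

In Section \ref{sec: paths} we construct continuous systems of short paths.
A wall has dimension $q-1$, while we control the $L^q$ norm of $df$ on it.
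This gain of one dimension makes a geometric series converge.

In Section \ref{sec: proof} we prove Theorem \ref{thm: main} by induction
from small cubes to large ones.

Section \ref{sec: two} treats maps of the two-sphere, for which we need
an exponent larger than $2$.

In Section \ref{sec: geodesics} we deduce Theorem \ref{thm: geodesic} and
Corollaries \ref{cor: ricci} and \ref{cor: mechanics}.

\section{Width by loops}\label{sec: width}

All manifolds are connected. Let $S^1=\R/\Z$. For a space $Y$ let $\Lambda Y$ be
the space of continuous maps $S^1\to Y$ with the compact-open topology,
and let $\ev:\Lambda Y\times S^1\to Y$ be the evaluation map.
We write $\Lambda^LM\subset\Lambda M$ for the subspace of loops of length at most $L$.

\begin{definition}
Let $q\geq2$ and $a\in H_q(M)$.
\begin{enumerate}
\item A \emph{sweep-out} of $a$ is a singular $(q-1)$-cycle $Z$ in $\Lambda M$
with $\ev_*([Z]\times[S^1])=a$.
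\item The \emph{width} $\W(M,a)$ is the infimum of the numbers $L$ such that
$a$ has a sweep-out contained in $\Lambda^LM$.
\end{enumerate}
\end{definition}

We use the following classical fact \cite{LF}, \cite[Chapters 1 and 2]{Klingenberg}.
If $M$ has no closed geodesic of length at most $L$, then every compact family of
$H^1$ loops with $\int_{S^1}|\dot\sigma|^2\leq L^2$ is homotopic to a family of constant loops.

\begin{proposition}\label{prop: minmax}
If $a\neq0$, then $\ell(M)\leq\W(M,a)$.
\end{proposition}

\begin{proof}
Let $Z$ be a sweep-out of $a$ in $\Lambda^LM$ and let $\epsilon>0$.
The loops of $Z$ form a compact, hence equicontinuous, family. For large $N$
we may therefore homotope them to the inscribed geodesic polygons with vertices at
times $i/N$. The side lengths $l_1,\dots,l_N$ depend continuously on the loop, and
$\sum l_i\leq L$. Reparametrize so that the $i$-th side is traversed at constant speed in time
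$(l_i+\epsilon/N)/(\sum l_j+\epsilon)$. The resulting family is continuous in $H^1$
and has speed at most $L+\epsilon$.

If $\ell(M)>L+\epsilon$, it follows that $Z$ is homologous to a cycle of constant loops.
On constant loops $\ev$ factors through the projection that forgets $S^1$.
Hence $a=0$, a contradiction.
\end{proof}

Let $q\geq 2$ and $I=[0,1]^q$. Fix a homeomorphism $S^{q-2}\wedge S^1\to\partial I$.
It defines a family of based loops in $\partial I$ parametrized by $S^{q-2}$.
Let $z_I$ be the image of a reduced fundamental cycle of $S^{q-2}$ under this family.
Then $\ev_*([z_I]\times[S^1])$ generates $H_{q-1}(\partial I)$.
For $q=2$, the cycle $z_I$ is the boundary loop of the square minus a constant loop.

\begin{notation}
All cubes have sides parallel to the axes. For a cube $Q$, let $u_Q:I\to Q$ be
the composition of a dilation and a translation, and let $z_Q$ be the image of $z_I$
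under $u_Q$. For a smooth map $f:\R^q\to M$ put
\[ \Lambda^L_f=\{\sigma\in\Lambda\R^q:\ f\circ\sigma\text{ has length at most }L\}. \]
If $f$ is constant outside a cube, it defines a map of $S^q=\R^q\cup\{\infty\}$.
We write $[f]\in H_q(M)$ for the image of the fundamental class.
\end{notation}

\begin{lemma}\label{lem: criterion}
Suppose that $f$ is constant on $A=\R^q\setminus\operatorname{int}Q$.
If $z_Q$ bounds in $\Lambda^L_f$, then $\W(M,[f])\leq L$.
\end{lemma}

\begin{proof}
Note that $\Lambda A\subset\Lambda_f^L$. A chain with boundary $z_Q$ defines a class
$\zeta\in H_{q-1}(\Lambda^L_f,\Lambda A)$. The boundary of
$\ev_*(\zeta\times[S^1])\in H_q(\R^q,A)$ is $\pm[\partial Q]$, so this class is a generator of
$H_q(\R^q,A)$. Composition with $f$ sends $\Lambda A$ to a single constant loop $*$.
It takes $\zeta$ to an element of
$H_{q-1}(\Lambda^LM,*)=H_{q-1}(\Lambda^LM)$, which by naturality sweeps out $\pm[f]$.
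\end{proof}

We will shorten loops by replacing their arcs with prescribed paths.

\begin{definition}
Let $X\subset\R^q$ and $d>0$.
\begin{enumerate}
\item A \emph{path system of range $d$ on $X$} assigns to each pair $x,y\in X$ with
$|x-y|\leq d$ a path $\gamma(x,y):[0,1]\to\R^q$ from $x$ to $y$. We require that
$\gamma(x,y)$ depend continuously on $(x,y)$ in the uniform topology, and that $\gamma(x,x)$ be constant.
The \emph{cost} of $\gamma$ is the supremum of the lengths of the paths $f\circ\gamma(x,y)$.
\item Put $t_i=i/N$. A loop $\sigma$ in $X$ is \emph{$(N,d)$-fine} if each arc
$\sigma([t_{i-1},t_i])$ has diameter at most $d$. For such a loop, $\sigma^\gamma$ is
obtained by replacing the $i$-th arc with $\gamma(\sigma(t_{i-1}),\sigma(t_i))$ for every $i$.
\end{enumerate}
\end{definition}

If $\gamma$ has cost at most $c$, then $\sigma\mapsto\sigma^\gamma$ is a continuous map from the
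$(N,d)$-fine loops in $X$ to $\Lambda_f^{Nc}$. We use the same notation for its action on chains.

\begin{lemma}\label{lem: switch}
Let $\gamma,\gamma'$ be path systems of range $d$ on $X$, of cost at most $c$.
On the space of $(N,d)$-fine loops in $X$ the following hold.
\begin{enumerate}
\item The maps $\sigma\mapsto\sigma^\gamma$ and $\sigma\mapsto\sigma^{\gamma'}$ are homotopic in $\Lambda_f^{2Nc}$.
\item If all paths of $\gamma$ lie in a set $A\supset X$, then $\sigma\mapsto\sigma^\gamma$ is
homotopic to the inclusion in $\Lambda A$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$ put $s_i=t_{i-1}+\tau/N$. Follow $\gamma(\sigma(t_{i-1}),\sigma(s_i))$ on
$[t_{i-1},s_i]$ and $\gamma'(\sigma(s_i),\sigma(t_i))$ on $[s_i,t_i]$.
When one of these time intervals shrinks to a point, so does the corresponding path.
Thus the loop depends continuously on $(\sigma,\tau)$, which proves (1).
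For (2), follow $\sigma$ itself on $[s_i,t_i]$.
\end{proof}

\section{The choice of a grid}\label{sec: grid}

Let $f:\R^q\to M$ be a non-constant smooth map that is constant outside a ball
contained in $(\frac12,1)^q$. Put
\[ \rho=|df|,\qquad E=\int_{\R^q}\rho^q. \]
Given $v\in[0,\frac12]^q$ and $j\geq0$, put $r_j=2^{-j}$. The hyperplanes
$\{x_i=v_i+kr_j\}$, for $1\le i\le q$ and $k\in\Z$, will be called \emph{walls of level $j$}.
Their union is denoted by $X_j$, so that $X_j\subset X_{j+1}$. They divide $\R^q$ into
\emph{cubes of level $j$}. The map $f$ is constant outside the interior of the cube
$Q_0=v+[0,1]^q$.

\begin{lemma}\label{lem: grid}
There is $v\in[0,\frac12]^q$ such that, for all $j\geq0$ and all walls $P$ of level $j$,
\[ r_j\int_P\rho^q\leq8E. \]
\end{lemma}

\begin{proof}
We choose each coordinate $v_i$ separately. Let $h(t)$ be the integral of $\rho^q$ over
$\{x_i=t\}$, so that $\int h=E$. The inequality fails at level $j$ only if $v_i$ is congruent
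modulo $r_j$ to a point of $\{h>8\cdot2^jE\}$. The set of such $v_i\in[0,1)$ has measure at most
$2^j|\{h>8\cdot2^jE\}|$. Summing over $j$ gives
\[ \sum_{j\geq0}2^j\,|\{h>8\cdot2^jE\}|
=\int\sum_{j\geq0:\ 2^j<h(t)/8E}2^j\,dt\leq\int\frac{h(t)}{4E}\,dt=\frac14. \]
Hence some $v_i\in[0,\frac12]$ works for all $j$.
\end{proof}

We fix such a vector $v$. The quantity in the lemma is invariant under rescaling. If we
replace $f(x)$ by $f(v+r_jx)$, then $X_j$ becomes the union of the walls of the unit grid,
and the integral of the new function $\rho^q$ over each wall is at most $8E$.
This is where the conformal exponent $q$ is used.

\section{Continuous systems of short paths}\label{sec: paths}

For a single pair of points, the next lemma is the estimate behind Morrey's inequality.
What we need is that the paths can be chosen continuously.

\begin{lemma}\label{lem: paths}
Let $0<\alpha\leq1$ and $\kappa>0$. Let $w:\R^q\to[0,\infty)$ be a bounded Borel function
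whose mean over every ball of radius $r\leq1$ is at most $\kappa r^{\alpha-1}$.
Then there is a path system $\gamma$ of range $1$ on $\R^q$, consisting of polygonal paths, such that
\begin{enumerate}
\item $\gamma(x,y)$ lies in the closed ball of radius $2|x-y|$ about $x$;
\item $\int_{\gamma(x,y)}w\,ds\leq C(q,\alpha)\,\kappa\,|x-y|^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=2q+1$, define $\delta$ by $2m\delta^\alpha=\frac12$, and put
$K=2(\delta/2)^{\alpha-1}$. Note that $2m\delta\leq\frac12$. Let
\[ \Omega=\{(x,y)\in\R^q\times\R^q:\ 0<|x-y|\leq1\}. \]
For $(x,y)\in\Omega$ write $r=|x-y|$ and $\lambda(t)=(1-t)x+ty$.

Call an affine segment $\mu:[0,1]\to\R^q$ \emph{admissible} for $(x,y)$ if
\[ |\mu(0)-x|<\delta r,\qquad|\mu(1)-y|<\delta r,\qquad\int_\mu w\,ds<K\kappa r^\alpha. \]
Every pair has an admissible segment. Indeed, by Fubini's theorem the mean of
$\int_{\lambda+e}w\,ds$ over the vectors $e$ with $|e|<\delta r/2$ is at most
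$r\kappa(\delta r/2)^{\alpha-1}=\frac12K\kappa r^\alpha$.
A fixed segment is admissible for an open subset of $\Omega$.

The space $\Omega$ has covering dimension $2q$. So it has a locally finite open cover
$U_1,U_2,\dots$ of multiplicity at most $m$, with segments $\mu_i$ admissible for all pairs in $U_i$.
Choose a partition of unity $\theta_i$ with $\operatorname{supp}\theta_i\subset U_i$.
Choose also continuous functions $\eta_i:\Omega\to[0,1]$ that are supported in $U_i$ and equal to $1$ on
$\operatorname{supp}\theta_i$. Put
\[ \tau_0=0,\qquad\tau_i=\theta_1+\dots+\theta_i,\qquad
p_i(t)=(1-\eta_i)\lambda(t)+\eta_i\mu_i(t). \]
All of these depend continuously on $(x,y)$, and $|p_i(t)-\lambda(t)|\leq\eta_i\delta r$.

We define path systems $\gamma^0,\gamma^1,\dots$ satisfying (1).
Let $\gamma^0(x,y)=\lambda$. Suppose that $\gamma^k$ is defined.
For each $i$ with $\eta_i(x,y)>0$, form the following path from $\lambda(\tau_{i-1})$ to $\lambda(\tau_i)$:
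\begin{itemize}
\item follow $\gamma^k(\lambda(\tau_{i-1}),p_i(\tau_{i-1}))$;
\item follow $p_i$ from $p_i(\tau_{i-1})$ to $p_i(\tau_i)$;
\item follow $\gamma^k(\lambda(\tau_i),p_i(\tau_i))$ backwards.
\end{itemize}
The middle part is constant if $\theta_i=0$. Otherwise $\eta_i=1$, and the middle part is a
subsegment of $\mu_i$. Let $\gamma^{k+1}(x,y)$ be the concatenation of these paths in increasing order of $i$.
The $i$-th path takes time $\eta_i/\sum_j\eta_j$, divided equally among its three parts.
An omitted index has $\tau_i=\tau_{i-1}$, so the concatenation is well defined and runs from $x$ to $y$.

If $\eta_i<1$, then the $i$-th path lies within $2\eta_i\delta r$ of the point
$\lambda(\tau_i)$. Thus it shrinks to a point as $\eta_i\to0$. Since the cover is
locally finite, $\gamma^{k+1}$ is continuous on $\Omega$.
The whole path lies within $2\delta r\leq r$ of the segment $\lambda$. This gives (1), and it shows that
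$\gamma^{k+1}$ extends continuously to the diagonal by constant paths.

We claim that
\begin{equation}\label{eq: series}
\int_{\gamma^k(x,y)}w\,ds\leq2mK\kappa r^\alpha+2^{-k}r\sup w.
\end{equation}
This is clear for $k=0$. The path $\gamma^{k+1}(x,y)$ consists of at most $m$ subsegments of
admissible segments, and at most $2m$ paths of $\gamma^k$ between points at distance at most $\delta r$.
By induction its integral is at most
\[ mK\kappa r^\alpha+2m\left(2mK\kappa\delta^\alpha r^\alpha+2^{-k}\delta r\sup w\right)
\leq2mK\kappa r^\alpha+2^{-k-1}r\sup w. \]
This proves \eqref{eq: series}. Take $\gamma=\gamma^k$ with $k$ so large that $2^{-k}\sup w\leq\kappa$.
Since $r\leq r^\alpha$, we obtain (2) with $C(q,\alpha)=2mK+1$.
\end{proof}

We now return to the map $f$ and the grid of Section \ref{sec: grid}.

\begin{proposition}\label{prop: walls}
There is a constant $C_1(q)$ such that for every $j\geq0$ there is a path system $\gamma_j$ of
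range $r_j/10$ on $X_j$, whose paths lie in $X_j$ and whose cost is at most $C_1(q)E^{\frac1q}$.
\end{proposition}

\begin{proof}
After rescaling, $X=X_j$ is the union of the walls of the unit grid, and
$\int_F\rho^q\leq8E$ for every $(q-1)$-dimensional face $F$ of a unit cube.
Let $U$ be the open $\frac14$-neighbourhood of $X$. Define a retraction $R:U\to X$ by radial projection
from the center $o$ of each cube:
\[ R(x)=o+\frac{x-o}{2\|x-o\|_\infty}. \]
On $U$ we have $\|x-o\|_\infty>\frac14$, so $R$ is locally Lipschitz with constant at most $4\sqrt q$.
Put $w=\rho\circ R$ on $U$, and $w=0$ elsewhere.

Let $B$ be a ball of radius $r\leq1$. In the pyramid with apex $o$ over a face $F$, the points of $U$ are
$x=o+t(p-o)$ with $p\in F$ and $\frac12<t\leq1$. In these coordinates $w(x)=\rho(p)$ and
$dx=\frac12t^{q-1}dt\,dp$. Since $|p-o|\geq\frac12$, for each $p$ the set of $t$ with $x\in B$
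has length at most $4r$. The ball meets at most $2q\cdot4^q$ pyramids. Therefore
\[ \int_Bw^q\leq2q\cdot4^q\cdot4r\cdot8E. \]
By H\"older's inequality, the mean of $w$ over $B$ is at most $C(q)E^{\frac1q}r^{\frac1q-1}$.

Apply Lemma \ref{lem: paths} with $\alpha=\frac1q$ to obtain a path system $\gamma$.
If $x,y\in X$ and $|x-y|\leq\frac1{10}$, then $\gamma(x,y)$ lies in $U$.
Put $\gamma_j(x,y)=R\circ\gamma(x,y)$. This is a path in $X$ from $x$ to $y$, and the length of its image
under $f$ is at most
\[ 4\sqrt q\int_{\gamma(x,y)}w\,ds\leq C_1(q)E^{\frac1q}. \qedhere \]
\end{proof}

\section{Proof of the width inequality}\label{sec: proof}

In this section $q\geq3$. We first show how to assemble cycles of loops.
Divide $I$ into $2^q$ equal cubes $Q'$, and let $Y$ be the union of their boundaries.

\begin{lemma}\label{lem: add}
There is a singular $(q-1)$-chain $b_I$ in $\Lambda Y$ with
\[ \partial b_I=z_I-\sum_{Q'}z_{Q'}. \]
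\end{lemma}

\begin{proof}
The space $Y$ is the $(q-1)$-skeleton of a contractible complex, so it is $(q-2)$-connected.
In particular it is simply connected. Hence free and based homotopy classes of maps
$\partial I\to Y$ agree, and $\pi_{q-1}(Y)\cong H_{q-1}(Y)$ by the Hurewicz theorem.
The relation $[\partial I]=\sum[\partial Q']$ in homology therefore gives
\[ [u_I|_{\partial I}]=\sum_{Q'}[u_{Q'}|_{\partial I}]\quad\text{in }\pi_{q-1}(Y). \]
Let $\Omega Y$ be the based loop space, and consider the composition
\[ \pi_{q-1}(Y)\cong\pi_{q-2}(\Omega Y)\longrightarrow H_{q-2}(\Omega Y)\longrightarrow H_{q-2}(\Lambda Y). \]
It is a homomorphism, because $q-2\geq1$. It sends the class of a based map $u:\partial I\to Y$ to
$u_*[z_I]$. The class $u_*[z_I]$ depends only on the free homotopy class of $u$.
Thus $[z_I]=\sum[z_{Q'}]$ in $H_{q-2}(\Lambda Y)$.
\end{proof}

Fix $b_I$ once and for all, and let $b_Q$ be its image under $u_Q$.
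The loops occurring in $z_I$ and $b_I$ form an equicontinuous family.
So there is $N=N(q)$ such that all of them are $(N,\frac1{20})$-fine.

\begin{proof}[Proof of Theorem \ref{thm: main}]
We may assume that $f$ is not constant. For small $\epsilon>0$, precompose $f$ with a smooth self-map of
$S^q$ of degree one that is constant on the $\epsilon$-ball about a pole, is the identity outside the
$2\epsilon$-ball, and has derivative bounded independently of $\epsilon$.
This preserves $f_*[S^q]$ and changes $\int|df|^q$ by $O(\epsilon^q)$.
The integral is conformally invariant. Using stereographic projection and a similarity, we may therefore
assume that $f:\R^q\to M$ is as in Section \ref{sec: grid}.

Let $\gamma_j$ be the path systems of Proposition \ref{prop: walls}, and put
\[ c=C_1(q)E^{\frac1q},\qquad L=2Nc. \]
If $Q$ is a cube of level $j$, then the loops of $z_Q$ lie in $X_j$ and those of $b_Q$ lie in $X_{j+1}$.
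All of them are $(N,d)$-fine for $d=r_j/20=r_{j+1}/10$. Choose $J$ with $r_J\max\rho\leq c$.
We prove the following by descending induction on $j\leq J$:
\begin{equation}\label{eq: claim}
z_Q^{\gamma_j}\text{ bounds in }\Lambda^L_f\text{ for every cube }Q\text{ of level }j.
\end{equation}

Let $j=J$. Straight segments form a path system $\lambda$ of range $r_J/10$ and cost at most $c$.
By Lemma \ref{lem: switch}(1), $z_Q^{\gamma_J}$ is homologous to $z_Q^\lambda$ in $\Lambda^L_f$.
The loops of $z_Q^\lambda$ are polygons of Euclidean length at most $Nr_J$. Shrinking them by homotheties to the
center of $Q$ is a homotopy in $\Lambda_f^L$. It ends at a cycle of positive dimension in a single point,
and such a cycle bounds.

Let $j<J$, and let $Q'$ run over the cubes of level $j+1$ in $Q$.
Both $\gamma_j$ and $\gamma_{j+1}$ restrict to path systems of range $r_j/20$ on $X_j$.
By Lemma \ref{lem: switch}(1), $z_Q^{\gamma_j}$ is homologous to $z_Q^{\gamma_{j+1}}$ in $\Lambda_f^L$.
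By Lemma \ref{lem: add},
\[ z_Q^{\gamma_{j+1}}=\partial\big(b_Q^{\gamma_{j+1}}\big)+\sum_{Q'}z_{Q'}^{\gamma_{j+1}}. \]
The chain $b_Q^{\gamma_{j+1}}$ lies in $\Lambda_f^{Nc}$, and each term of the sum bounds in $\Lambda^L_f$
by the inductive hypothesis. This proves \eqref{eq: claim}.
Note that $L$ does not grow in the induction, since adding chains of loops does not lengthen any loop.

Finally take $Q=Q_0$. The map $f$ is constant on $X_0$, so $\Lambda X_0\subset\Lambda^L_f$.
By Lemma \ref{lem: switch}(2), $z_{Q_0}$ is homologous to $z_{Q_0}^{\gamma_0}$ in $\Lambda X_0$.
Hence $z_{Q_0}$ bounds in $\Lambda_f^L$, and Lemma \ref{lem: criterion} gives
\[ \W(M,[f])\leq2N(q)\,C_1(q)\,E^{\frac1q}. \]
The last assertion of the theorem follows from Proposition \ref{prop: minmax}.
\end{proof}

\begin{remark}
Lemma \ref{lem: add} is false for $q=2$, because a concatenation of loops is not homologous to their
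formal sum in $H_0(\Lambda Y)$. This agrees with the known fact that a two-sphere with three long thin
legs has small area but no Birkhoff sweep-out by short loops; see \cite{Sabourau1}.
\end{remark}

\section{The width of two-spheres}\label{sec: two}

For maps of the two-sphere, an exponent larger than $2$ lets us apply Lemma \ref{lem: paths} on the whole plane.

\begin{proposition}\label{prop: two}
Let $p>2$, and let $f:\R^2\to M$ be smooth and constant on $A=\R^2\setminus(0,1)^2$. Then
$\W(M,[f])\leq C(p)\|df\|_{L^p}$.
\end{proposition}

\begin{proof}
We may assume that $f$ is not constant. By H\"older's inequality, the mean of $w=|df|$ over a disc of radius $r$
is at most $\|df\|_{L^p}r^{-2/p}$. Lemma \ref{lem: paths}, with $\alpha=1-\frac2p$, gives a path system $\gamma$
on $\R^2$ of cost $c\leq C(p)\|df\|_{L^p}$. We restrict it to range $\frac1{10}$.

Let $\sigma_1$ parametrize the boundary of $[-1,2]^2$ with constant speed, oriented like the boundary loop in $z_I$.
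For $t\in[0,1]$ let $\sigma_t$ be its image under the homothety with ratio $t$ about the corner $(-1,-1)$.
These loops are $(120,\frac1{10})$-fine. So $t\mapsto\sigma_t^\gamma$ is a path in $\Lambda_f^{120c}$.
It starts at a constant loop in $A$.

The paths of $\gamma$ between points of $\sigma_1$ stay within $\frac15$ of $\sigma_1$, and so lie in $A$.
By Lemma \ref{lem: switch}(2), the loop $\sigma_1^\gamma$ is homotopic in $A$ to $\sigma_1$, and hence to
the boundary loop of $I$. Since $A$ is path connected, $z_I$ bounds in $\Lambda_f^{120c}$.
Now apply Lemma \ref{lem: criterion}.
\end{proof}

\section{Lengths of closed geodesics}\label{sec: geodesics}

It remains to find a non-trivial sphere whose energy is controlled by the volume.
Let $(M,g_0)$ be a closed Riemannian $n$-manifold.

\begin{lemma}\label{lem: average}
Let $q\geq1$, and let $f_0:\R^q\to M$ be smooth and constant outside a ball $B\subset(0,1)^q$.
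There is a constant $C=C(M,g_0,f_0)$ with the following property. Whenever $g\leq\phi^2g_0$, the map $f_0$
is homotopic, through maps constant outside $B$, to a smooth map $f$ with
\[ \int_{\R^q}|df|_g^n\leq C\int_M\phi^n\,dV_{g_0}. \]
\end{lemma}

\begin{proof}
Embed $M$ smoothly in some $\R^D$. Choose $\epsilon>0$ so that the nearest-point projection $\pi$ is a smooth
submersion near the closed $\epsilon$-neighbourhood $T$ of $M$. For $e\in\R^D$ with $|e|\leq\epsilon$ put
\[ f_e(x)=\pi(f_0(x)+e). \]
Each $f_e$ is constant outside $B$ and is homotopic to $f_0$ through the maps $f_{te}$.
We have $|df_e|_{g_0}\leq C_2$, and hence $|df_e|_g\leq C_2\,\phi\circ f_e$, where $C_2$ does not depend on
$e$, $g$ or $\phi$. For every $x$,
\[ \int_{|e|\leq\epsilon}\phi(f_e(x))^n\,de\leq\int_T(\phi\circ\pi)^n\leq C_3\int_M\phi^n\,dV_{g_0}, \]
where $C_3$ depends only on $g_0$ and the embedding. Integrate over $x\in B$. By Fubini's theorem, some $f_e$
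satisfies the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: geodesic}]
If $g=\phi^2g_0$, then $\int_M\phi^n\,dV_{g_0}=\Vol(M,g)$. So it is enough to prove the second statement.

We first choose $q$ and $f_0$, independently of $g$. If $M$ is not simply connected, let $q=1$ and let $f_0$
represent a non-contractible loop. Otherwise $M$ is orientable and $H_n(M)\neq0$. In this case let $q$ be the
least positive integer with $H_q(M)\neq0$, so that $2\leq q\leq n$. By the Hurewicz theorem there is a smooth map
$f_0:\R^q\to M$, constant outside a ball in $(0,1)^q$, with $[f_0]\neq0$.

Let $f$ be given by Lemma \ref{lem: average}, and measure all norms with respect to $g$. We claim that
\begin{equation}\label{eq: final}
\ell(M,g)\leq C(n)\|df\|_{L^n}.
\end{equation}
Since $df$ is supported in the unit cube and $q\leq n$, we have $\|df\|_{L^q}\leq\|df\|_{L^n}$.

If $q=1$, then $f$ is a non-contractible loop of length at most $\|df\|_{L^n}$. A shortest loop in its free homotopy
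class is a closed geodesic. If $q=2$, apply Proposition \ref{prop: two} with $p=n>2$, followed by
Proposition \ref{prop: minmax}. If $q\geq3$, regard $f$ as a smooth map of $S^q$ by stereographic projection.
This preserves $\|df\|_{L^q}$, and Theorem \ref{thm: main} applies.

This proves \eqref{eq: final}, and the theorem follows from Lemma \ref{lem: average}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: ricci}]
Anderson and Cheeger \cite{AnC} proved that the class of closed Riemannian $n$-manifolds with
$\Ricci\geq-(n-1)$, injectivity radius at least $i$ and volume at most $V$ is precompact in the $C^\alpha$
topology, for $0<\alpha<1$. Hence it has finitely many members $(M_k,g_k)$ such that every member is
$2$-bilipschitz diffeomorphic to one of them.

Identify $(M,g_0)$ with such an $(M_k,g_k)$. If $g\leq\phi^2g_0$, then $g\leq(2\phi)^2g_k$ and
$dV_{g_k}\leq2^ndV_{g_0}$. The second statement of Theorem \ref{thm: geodesic}, applied to $g_k$, gives the result
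with the constant $4\max_kC(M_k,g_k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: mechanics}]
Consider the Jacobi metric $g=2(e-U)g_0$. The level $\{H=e\}$ is the unit cotangent sphere bundle of $g$.
Its periodic orbits are therefore reparametrized closed geodesics of $g$, and the action of an orbit is the
$g$-length of the geodesic. The set $\{H\leq e\}$ is the unit cotangent disc bundle of $g$. Its Liouville volume is
$\omega_n\Vol(M,g)$, where $\omega_n$ is the volume of the Euclidean unit ball.
The corollary now follows from Theorem \ref{thm: geodesic}.
\end{proof}

\end{document}
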